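\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\ha}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\cP}{\mathsf P}
\newcommand{\cY}{\mathsf Y}
\newcommand{\cT}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Motion by mean curvature of foams with tetrahedral vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the standard model of grain growth, the walls of a three-dimensional foam move by mean curvature and meet in threes at equal angles along edges, which meet in fours at tetrahedral vertices. We prove that this motion has a classical solution for a short time, starting from any compact foam of class $C^1$ that obeys Plateau's laws. The solution is smooth away from the vertices and of class $C^{1,\alpha}$ up to them. It continues for all time as a Brakke flow, which is classical near every point at which a tangent flow is one of the three Plateau cones. We obtain the motion by regarding the initial foam as a wire in four-dimensional space and spanning it with a film of least weighted area that meets every noncontractible loop. This spanning condition is what keeps the vertices from dissolving.
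\end{abstract}

\section{Introduction}

The walls of a dry foam and the grain boundaries of an isotropic polycrystal obey the rules found by Plateau. Three walls meet along each edge at angles of $120^\circ$, and four edges meet at each vertex like the rays joining the center of a regular tetrahedron to its corners. Taylor \cite{Tay76} proved these rules for area-minimizing sets. Following Mullins \cite{Mul56}, the coarsening of a polycrystal is modeled by letting each wall move with normal velocity equal to its mean curvature, with Plateau's rules holding at every instant. The first mathematical question about this model is whether such a motion exists, at least for a short time.

Weak solutions were introduced by Brakke \cite{Bra78}, and nontrivial ones were constructed from very general partitions by Kim \& Tonegawa \cite{KimTon17}. These constructions do not show that the junctions persist. Classical solutions for planar networks were obtained by Bronsard \& Reitich \cite{BroRei93} and, from irregular initial data, by Ilmanen, Neves \& Schulze \cite{INS19}. For surfaces, short-time existence was proved by Freire \cite{Fre10} for graphs, by Depner, Garcke \& Kohsaka \cite{DGK14} for three hypersurfaces with a common boundary, and by Schulze \& White \cite{SchWhi20} for clusters of any dimension and codimension. Weak solutions near triple junctions were studied by Tonegawa \& Wickramasekera \cite{TonWic16} and Stuvard \& Tonegawa \cite{StuTon25}.

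The results on classical motions of surfaces just listed allow edges but no vertices, although a typical grain has many vertices. To our knowledge, the existence of a classical motion in the presence of vertices has remained open. We prove it in the present article.

There are two difficulties. The first is analytical: the walls have corners, at which the linearized problem has singular solutions, so the usual Schauder theory does not apply. The second is topological. By parity, a surface that resembles three half-planes near the boundary of a ball must be singular inside. A surface that resembles the tetrahedral cone near the boundary of a ball need not contain a vertex, as shown by an example going back to Hardt (see Lawlor \& Morgan \cite{LawMor94} and David \cite{Dav09}). For static surfaces, tetrahedral points have been studied by Colombo, Edelen \& Spolaor \cite{CES22} and, recently, by Caselli \& Lihn \cite{CasLih26}.

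Our approach comes from the solution of the Kirchhoff--Plateau problem by Giusteri, Lussardi \& Fried \cite{GLF17}, which builds on the notion of spanning of Harrison \& Pugh \cite{HarPug16} and De Lellis, Ghiraldin \& Maggi \cite{DGM17}. In that work a film is never parametrized. It is a set that meets every noncontractible loop in the complement of a wire. The film is minimized exactly for each value of the remaining data, and the loops carry topological information to the limit as those data vary. We use the same strategy one dimension higher. The wire is the initial foam, placed in a hyperplane of $\R^4$, and the varying datum is the weight in the elliptic regularization of Ilmanen \cite{Ilm94}. The horizontal slices of the minimizing films approximate the motion. The spanning condition forces a vertex into each relevant slice, and the resulting density bound survives in the limit.

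The closest earlier work is that of Schulze \& White \cite{SchWhi20}. They also apply elliptic regularization to clusters, they preserve the edges by a parity argument, and we use their regularity theorem away from the vertices. Combining the persistence of singular points with a linearization is an idea of Simon \cite{Sim93}. It was applied to static tetrahedral cones in \cite{CES22} and to moving planar networks in \cite{TonWic16}. Our contributions are the persistence of vertices along the motion and a decay estimate at a moving vertex.

In Section \ref{sec:formulation} we define foams, their motions, and the spanning condition, and we state the known results that we use. In Section \ref{sec:existence} we construct a weak motion (Theorem \ref{thm:weak}) and prove its regularity near Plateau cones (Theorem \ref{thm:local}). Short-time existence follows in Theorem \ref{thm:main}, and Theorem \ref{thm:later} describes the motion at later times.

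\section{Formulation of the problem}\label{sec:formulation}

\subsection{Foams}

We write $\ha^d$ for the $d$-dimensional Hausdorff measure and $B_r(x)$ for open balls, with $B_r:=B_r(0)$. Let $a_1,\dots,a_4$ be unit vectors in $\R^3$ with $a_i\cdot a_j=-1/3$ for $i\ne j$, and set $\omega:=\arccos(-1/3)$. A \emph{Plateau cone} is a congruent copy of one of three sets:
\begin{itemize}
\item a plane $\cP$;
\item the union $\cY$ of three half-planes meeting at $120^\circ$;
\item the union $\cT$ of the six sectors spanned by the pairs $a_i,a_j$.
\end{itemize}
Their densities are $\Theta_\cP=1$, $\Theta_\cY=3/2$, and $\Theta_\cT=3\omega/\pi\approx1.82$. We fix once and for all an exponent
\[
0<\alpha<\frac\pi\omega-1\approx0.644\,.
\]

\begin{defn}\label{def:foam}
A set $\Gamma\subset\R^3$ is a \emph{Plateau surface} of class $C^1$ (or $C^{1,\alpha}$) if the following holds for each $p\in\Gamma$. There are a Plateau cone $Q$ centered at the origin and a homeomorphism $\phi$ of some $Q\cap B_r$ onto a neighborhood of $p$ in $\Gamma$, with $\phi(0)=p$. On each closed face of $Q$, the map $\phi$ is of class $C^1$ (or $C^{1,\alpha}$) and its differential at the origin is the inclusion. We call $p$ a \emph{wall point}, an \emph{edge point}, or a \emph{vertex} according as $Q$ is of type $\cP$, $\cY$, or $\cT$.

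A \emph{foam} is a nonempty compact Plateau surface such that the two sides of each wall point belong to different components of $\R^3\setminus\Gamma$. These components are the \emph{grains}.
\end{defn}

Throughout, $\Gamma_0$ is a foam of class $C^1$ with grains $G_i$, and $A:=\ha^2(\Gamma_0)$.

\begin{lem}\label{lem:initial}
The ratios $r^{-2}\ha^2(\Gamma_0\cap B_r(x))$ are uniformly bounded. If $r_k\to0$ and $p_k\in\R^3$, then a subsequence of $(\Gamma_0-p_k)/r_k$ converges locally either to the empty set or, face by face in $C^1$, to a Plateau cone. A limit of type $\cT$ occurs only if rescaled vertices of $\Gamma_0$ converge to its apex.
\end{lem}
\begin{proof}
In a chart as above, the Lipschitz constant of $\phi-\mathrm{id}$ on $Q\cap B_r$ tends to zero with $r$. Finitely many charts give the area bound. If $\dist(p_k,\Gamma_0)/r_k$ is bounded, we may assume that $p_k\to p\in\Gamma_0$ and use the chart at $p$. The rescaled sets are then images of translates of $Q$ under maps that tend to the identity, locally in $C^1$ on each face. A nonempty limit of translates of $Q$ is a Plateau cone. It is of type $\cT$ only if $Q$ is of type $\cT$ and the apexes converge.
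\end{proof}

\subsection{Weak and classical motions}

A \emph{smooth flow with triple edges} is a moving set that, near each of its points in space-time, has one of two forms. It is either a smooth hypersurface moving by mean curvature, or three such hypersurfaces, smooth up to a common moving boundary along which they meet at $120^\circ$.

A $d$-dimensional \emph{integral Brakke flow} is a family of Radon measures $\mu_t$, almost all of which are weights of integral varifolds with mean curvature $H\in L^2_{\rm loc}(d\mu_t\,dt)$, such that
\[
\int\varphi\,d\mu_{t_2}-\int\varphi\,d\mu_{t_1}\le\int_{t_1}^{t_2}\!\!\int\big(\de_t\varphi+\nabla\varphi\cdot H-\varphi|H|^2\big)\,d\mu_t\,dt
\]
for all $t_1<t_2$ and all nonnegative test functions $\varphi$. Convergence of flows means weak convergence of the measures $d\mu_t\,dt$. A \emph{static cone} is the constant flow given by that cone, with multiplicity one in the case of a Plateau cone. For $X=(x,t)$, the Gaussian ratio and the Gaussian density are
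\[
F(X,r):=(4\pi r^2)^{-d/2}\int e^{-|y-x|^2/4r^2}\,d\mu_{t-r^2}(y)\qquad\text{and}\qquad\Theta(X):=\lim_{r\to0}F(X,r)\,.
\]

We use the following facts. For (B1)--(B4), see Brakke \cite{Bra78}, Huisken \cite{Hui90}, Ilmanen \cite{Ilm94}, and White \cite{Whi97}.
\begin{itemize}
\item[(B1)] Integral Brakke flows with locally uniformly bounded masses have a subsequence that converges, at every time, to an integral Brakke flow. A flow in $\R^3\times\R$ that is invariant under vertical translations is, at almost all times, the product of an integral Brakke flow in $\R^3$ with $\R$.
\item[(B2)] The ratio $F(X,r)$ is nondecreasing in $r$. If $F(X,r)=\Theta(X)$, the flow shrinks self-similarly about $X$ on $[t-r^2,t)$. The density is at least $1$ on the space-time support, and it is upper semicontinuous jointly in the point and the flow. The last two properties also hold for flows in open sets, where a cutoff is inserted in $F$.
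\item[(B3)] If $d=2$, the support of $\mu_{t+s}$ lies within distance $2\sqrt s$ of that of $\mu_t$.
\item[(B4)] Suppose that a flow shrinks self-similarly about $(x,t)$ on $(-\infty,t)$ and has the same density at $(x',t')$, with $t'<t$. Then on $(-\infty,t)$ it is a static stationary cone, centered at both $x$ and $x'$.
\item[(B5)] Suppose that smooth flows with triple edges converge, in an open subset of space-time, to a static hyperplane or to three static half-hyperplanes meeting at $120^\circ$, with multiplicity one. Then the convergence is locally smooth. This is due to White \cite{Whi05} and to Schulze \& White \cite{SchWhi20}, respectively.
\end{itemize}
Applying (B2) to a static Plateau cone $Q$ and letting $r\to\infty$ shows that all its Gaussian ratios are at most $\Theta_Q$.

\begin{defn}\label{def:classical}
Let $\Gamma_t$ be the time slices of the space-time support of a Brakke flow in $\R^3$. The flow is \emph{classical} in an open subset of space-time if, within that set:
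\begin{itemize}
\item[(i)] $\mu_t=\ha^2\res\Gamma_t$, and $\Gamma_t$ is a Plateau surface of class $C^{1,\alpha}$;
\item[(ii)] the vertices form a locally finite family of disjoint trajectories, which are locally H\"older continuous with exponent $(1+\alpha)/2$;
\item[(iii)] away from these trajectories, $\Gamma_t$ is a smooth flow with triple edges;
\item[(iv)] at distance $r$ from a vertex, the curvatures of walls and edges are $O(r^{\alpha-1})$, locally uniformly in time.
\end{itemize}
\end{defn}

The problem is to find a flow that starts from $\Gamma_0$ and is classical in $\R^3\times(0,t_*)$ for some $t_*>0$.

\subsection{The spanning condition}

We write points of $\R^4$ as $(x,z)$ and let $e$ be the vertical unit vector. For $0<\eps<1$, we set
\[
Z:=\eps^{-2}\qquad\text{and}\qquad\Omega:=\{z<Z\}\setminus(\Gamma_0\times\{0\})\,.
\]
The set $\Gamma_0\times\{0\}$ has codimension two and plays the role of the wire.

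\begin{defn}
A relatively closed subset of $\Omega$ is \emph{spanning} if it meets every smooth embedded loop that is not contractible in $\Omega$.
\end{defn}

This is the maximal class of loops used in \cite{GLF17}. If $K\subset\{z>0\}$ is relatively closed in $\Omega$, we call the components of $(\Omega\cap\{z\ge0\})\setminus K$ its \emph{chambers}.

\begin{lem}\label{lem:chambers}
Such a set $K$ is spanning if and only if the sets $G_i\times\{0\}$ lie in pairwise different chambers.
\end{lem}
\begin{proof}
If two grains $G_i$ and $G_j$ lie in one chamber, we join them by an arc through $\{z>0\}\setminus K$ and return through $\{z<0\}$. The resulting loop can be taken smooth and embedded. It crosses $G_i\times\{0\}$, a properly embedded hypersurface of $\Omega$, exactly once. Hence it is not contractible, and it misses $K$.

Conversely, suppose that the chambers are different. Take a loop that misses $K$ and make it transverse to $\{z=0\}$. Each of its upper arcs joins two points of one grain, and can be deformed into that grain through the convex slab $\{0<z<Z\}$. The loop can then be pushed into $\{z<0\}$ and contracted. A loop that does not meet $\{z=0\}$ is also contractible.
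\end{proof}

In particular, the cylinder $\Gamma_0\times(0,Z)$ is spanning.

\subsection{Energy of the film}

Choose a smooth function $w$ on $\R$, bounded above and below by positive constants, with $w'$ negative and bounded, and with $w(z)=e^{-z/\eps}$ on $[-1,Z]$. The energy of a film $K$ is
\[
I_\eps(K):=\int_K w(z)\,d\ha^3\,.
\]
The next statement is a special case of the theorem of De Lellis, De Rosa \& Ghiraldin \cite{DDG19}, which extends that of \cite{DGM17} to variable integrands.

\begin{thm}[Minimization of the film energy]\label{thm:film}
The energy $I_\eps$ has a minimizer $K_\eps$ among countably $\ha^3$-rectifiable spanning sets. This minimizer is the support in $\Omega$ of $\ha^3\res K_\eps$, and it is minimal in the sense of Almgren: no Lipschitz deformation within a ball compactly contained in $\Omega$ lowers its energy.
\end{thm}

Thus $K_\eps$ is a minimal set for a smooth conformal metric. We call one of its points \emph{planar} or \emph{triple} if some tangent cone there is congruent to $\cP\times\R$ or to $\cY\times\R$. We need the following facts about minimal sets; see David \cite{Dav09} and Colombo, Edelen \& Spolaor \cite{CES22}.
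\begin{itemize}
\item[(M1)] Tangent cones of $K_\eps$ are minimal in the sense of Almgren and have multiplicity one. Families of such cones with bounded density are compact, with convergence of the area measures.
\item[(M2)] Such a cone that is invariant along a line is the product of a Plateau cone with that line (Taylor \cite{Tay76}). All but countably many points of $K_\eps$ have a tangent cone of this kind (Almgren's stratification, see \cite{Whi97}).
\item[(M3)] A minimal set sufficiently close in a small ball to $\cP\times\R$ is a smooth hypersurface in a smaller ball (Allard \cite{All72}). If it is sufficiently close to $\cY\times\R$, it consists there of three hypersurfaces, smooth up to a common boundary and meeting at $120^\circ$ (Simon \cite{Sim93}, Kinderlehrer, Nirenberg \& Spruck \cite{KNS78}).
\item[(M4)] A stable minimal hypercone in $\R^4$ with smooth embedded link is a hyperplane (Simons \cite{Sim68}).
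\end{itemize}

\section{Existence of classical motions}\label{sec:existence}

\subsection{The films and their limit}

We denote by $e^\top$ and $e^\perp$ the components of $e$ tangent and normal to $K_\eps$. The estimates in part (c) below are those of Ilmanen \cite{Ilm94}.

\begin{lem}\label{lem:film}
The minimizer $K=K_\eps$ has the following properties.
\begin{itemize}
\item[(a)] $K\subset\{0<z<Z\}$.
\item[(b)] The two sides of each planar point belong to different chambers.
\item[(c)] For $0\le h<h'\le Z$,
\[
\int_K|e^\perp|^2\,d\ha^3\le\eps A\qquad\text{and}\qquad\ha^3(K\cap\{h<z<h'\})\le(h'-h+\eps)A\,.
\]
\end{itemize}
\end{lem}
\begin{proof}
Diffeomorphisms of $\Omega$ preserve the spanning condition. Therefore
\begin{equation}\label{eq:variation}
\int_K\big(w\,\mathrm{div}_KV+w'\,e\cdot V\big)\,d\ha^3=0
\end{equation}
for every smooth field $V$, bounded together with its gradient, whose flow preserves $\Omega$.

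(a) Take $V=\psi(z)e$, with $\psi$ nonincreasing, positive for $z<0$, and zero for $z\ge0$. The integrand $w\psi'|e^\top|^2+w'\psi$ is negative where $z<0$ and zero elsewhere. Hence $K\subset\{z\ge0\}$.

Now let $x_0\notin\Gamma_0$ and $f:=z+|x-x_0|^2/(7\eps)$. Take $V=\psi(f-\delta)\nabla f$ with $\delta>0$ small. On $\{z\ge0\}$ this field is supported near $(x_0,0)$, and we cut it off below. The integrand is at most $w\psi(f-\delta)(6/7-1)/\eps$. Hence $K$ misses $\{f<\delta\}$, which contains $(x_0,0)$.

(b) Otherwise we could remove a small open piece of $K$ without joining two chambers. By Lemma \ref{lem:chambers}, this would give a spanning set of lower energy.

(c) Let $a$ and $b$ be the images under the coordinate $z$ of the measures $|e^\top|^2\ha^3\res K$ and $\ha^3\res K$. Taking $V=e^{z/\eps}\psi(z)e$ with $\psi\in C^\infty_c(0,Z)$ gives
\[
\eps a'=-(b-a)\le0
\]
in the sense of distributions. So $a$ is a nonnegative nonincreasing function, and
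\[
I_\eps(K)=\int e^{-z/\eps}\,db=\eps\big(a(0^+)-e^{-Z/\eps}a(Z^-)\big)\ge\eps\,a(0^+)(1-e^{-Z/\eps})\,.
\]
The cylinder has energy $\eps A(1-e^{-Z/\eps})$, whence $a\le A$. Both estimates follow from $b=a-\eps a'$.
\end{proof}

By a \emph{tetrahedral net} in a two-sphere we mean the image of $\cT\cap\de B_1$ under a homeomorphism of spheres. Part (c) of the next lemma is where the spanning condition produces vertices. A static argument of the same kind appears in \cite{CES22}.

\begin{lem}\label{lem:junction}
Let $K=K_\eps$.
\begin{itemize}
\item[(a)] There is an absolute constant $\delta_0>0$ such that each point of $K$ of density less than $3/2+\delta_0$ is planar or triple.
\item[(b)] Let $D\subset\{0<z<Z\}$ be a closed two-dimensional disk. Suppose that $\de D$ meets $K$ only at planar points, transversally, and an odd number of times. Then $D$ contains a point of density at least $3/2$.
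\item[(c)] Let $B\subset\{0<z<Z\}$ be a closed horizontal three-dimensional ball. Suppose that $K\cap\de B$ is a tetrahedral net of planar and triple points, and that the sheets and the triple set of $K$ are transverse to $\de B$. Then $B$ contains a point of density at least $\Theta_\cT$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Let $Q$ be a tangent cone of density less than $\Theta_\cT$. By (M2), its points other than the origin are planar or triple. If all are planar, then $Q$ is a hyperplane by (M3) and (M4). Otherwise $Q$ has a point of density $3/2$ on the unit sphere.

Consider a sequence of cones of the second kind whose densities tend to $3/2$. Any limit has density $3/2$ at the origin and at a point of the unit sphere. It is therefore invariant along a line, and is congruent to $\cY\times\R$. By (M3), the cones of the sequence are eventually congruent to $\cY\times\R$ as well. This gives $\delta_0$.

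(b) If not, then by (a) the set $K$ is a properly embedded smooth hypersurface near $D$. Its intersection number with $\de D$ would be even.

(c) Any two of the four regions of the net are adjacent across planar points. By Lemma \ref{lem:film}(b), the regions lie in four different chambers. Choose three of them, and let $\Sigma$ be the set of triple points at which exactly these three meet. Along the triple set the adjacent chambers are locally constant. So $\Sigma$ is a smooth surface, and it meets $\de B$ transversally in exactly one point.

Suppose that the density is less than $\Theta_\cT$ on $B$, and hence near $B$. By (M2), there is an arbitrarily small vertical translate $B'$ of $B$ in which $K$ has only planar and triple points. By (M3), the same is true in a neighborhood of $B'$, and $\Sigma$ is properly embedded in that neighborhood. Its intersection number with $\de B'$ must then be even, but it equals one.
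\end{proof}

By \eqref{eq:variation}, $K_\eps$ has mean curvature $-e^\perp/\eps$. Consequently the translates
\[
\KK^\eps_t:=K_\eps-(t/\eps)e
\]
form an integral Brakke flow in $\{0<z+t/\eps<Z\}$. As $\eps\to0$, these regions exhaust $\R^4\times(0,\infty)$. The tangent flows of $\KK^\eps$ are the static tangent cones of $K_\eps$, so its Gaussian densities are the densities of $K_\eps$. Let $E^\eps_i$ be the chamber containing $G_i\times\{0\}$.

\begin{thm}[Existence of a weak motion]\label{thm:weak}
Along a sequence $\eps\to0$, the flows $\KK^\eps$ converge to $\M\times\R$, where $\M=(\mu_t)_{t>0}$ is an integral Brakke flow in $\R^3$ with $\mu_t\to\ha^2\res\Gamma_0$ as $t\to0$. If $x\in G_i$ and $\dist(x,\Gamma_0)>2\sqrt t$, then $(x,t/\eps)\in E^\eps_i$ for all small $\eps$ in the sequence.
\end{thm}
\begin{proof}
Lemma \ref{lem:film}(c) and (B1) provide a limit flow. Translating $\KK^\eps$ vertically by $h$ amounts to shifting time by $\eps h$. The limit is therefore vertically invariant and has the form $\M\times\R$, with $\mu_t(\R^3)\le A$. We take $\mu_t$ to be left-continuous. By Brakke's inequality, $\mu_t$ has a limit $\mu_0$ as $t\to0$.

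Let $S(h)\subset\R^3$ be the vertical projection of $K_\eps\cap\{z\le h\}$. The Jacobian of the projection is $|e^\perp|$, so Lemma \ref{lem:film}(c) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:shadow}
\ha^3(S(h))\le A\sqrt{\eps(h+\eps)}\,.
\end{equation}
If $x\in G_i\setminus S(h)$, then $(x,h)\in E^\eps_i$.

Take times $t_k\to0$ at which the slices of the flows converge, and then $\eps_k\to0$ sufficiently fast. In $\R^3\times(0,1)$, the area measures of $\KK^{\eps_k}_{t_k}$ tend to $\mu_0\times dz$. By \eqref{eq:shadow}, the correspondingly translated chambers tend to $G_i\times(0,1)$ in $L^1$. The perimeter measures of the chambers add up to at most twice the area measure of the film. Those of the grains add up to exactly $2\ha^2\res\Gamma_0$. Lower semicontinuity of perimeter yields $\mu_0\ge\ha^2\res\Gamma_0$, and equality follows from $\mu_0(\R^3)\le A$.

For the last assertion, choose a closed ball $B$ about $x$ at distance greater than $2\sqrt t$ from $\Gamma_0$, and choose $s\in(0,t)$ with $2A\sqrt s<\ha^3(B)$. For small $\eps$, \eqref{eq:shadow} provides $x'\in B$ with $(x',s/\eps)\in E^\eps_i$. By (B2) and (B3), for small $\eps$ the flow $\KK^\eps$ misses $B\times\{0\}$ at all times in $[s,t]$. This means that the connected set $B\times[s/\eps,t/\eps]$ misses $K_\eps$, so it lies in $E^\eps_i$.
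\end{proof}

From now on, $\eps$ ranges in this sequence, and $\M$ is extended to $t=0$ by $\mu_0$. By (B2) and Lemma \ref{lem:initial}, the ratios $r^{-2}\mu_t(B_r(x))$ are uniformly bounded. Gaussian ratios therefore pass to the limit along convergent sequences of rescalings.

\subsection{Persistence of the Plateau cones}

The \emph{rescaling} of $\M$ about $(p,t)$ at scale $r$ is the flow $s\mapsto r^{-2}\mu_{t+r^2s}(p+r\,\cdot\,)$. Its \emph{approximations} are the corresponding rescalings of $\KK^\eps$ about $((p,0),t)$. We identify $\R^3$ with $\R^3\times\{0\}$.

\begin{lem}\label{lem:smooth}
Suppose that rescalings $\M^k$ of $\M$ converge to a static Plateau cone $Q$ on $\R^3\times J$, with $J$ an open interval. Let $Q_0$ be the apex of $Q$ if $Q$ is of type $\cT$, and the empty set otherwise.
\begin{itemize}
\item[(a)] On compact subsets of $(\R^3\setminus Q_0)\times J$, the flows $\M^k$ are eventually smooth flows with triple edges, and they converge smoothly. The same holds, away from $Q_0\times\R$, for any sequence of approximations converging to $Q\times\R$.
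\item[(b)] If $Q=\cT$ and $J'\subset J$ is compact, then for large $k$ the flow $\M^k$ has a point of density at least $\Theta_\cT$ in $B_1$ at every time in $J'$.
\end{itemize}
\end{lem}
\begin{proof}
Consider approximations converging to $Q\times\R$. On compact sets away from $Q_0\times\R$, their densities are eventually less than $3/2+\delta_0$, by (B2). By Lemma \ref{lem:junction}(a) and (M3) they are smooth flows with triple edges there, and by (B5) they converge smoothly.

There are thresholds $\eps_k$ such that this applies to every choice of parameters $\eps\le\eps_k$. Hence, for each $m$, the $C^m$ distance from $Q\times\R$ on a given compact set tends to zero uniformly in $\eps\le\eps_k$. Letting $\eps\to0$ with $k$ fixed, the Arzel\`a--Ascoli theorem gives the same estimates for $\M^k$. Wherever $\M^k$ is of class $C^3$, its tangent flows are static cones of type $\cP$ or $\cY$. Repeating the argument for its blow-ups shows that it is of class $C^m$ there for every $m$. This proves (a).

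For (b), let $k$ be large and $\eps\le\eps_k$. At each time in $J'$, Lemma \ref{lem:junction}(c) applies to the approximation and the horizontal ball $\overline B_{1/2}$. We let $\eps\to0$ and use (B2).
\end{proof}

Let $Q$ be a Plateau cone or the empty set. We say that rescalings $\M^k$ about $(p_k,t_k)$, at scales $r_k\to0$, \emph{issue from} $Q$ in either of two cases:
\begin{itemize}
\item[(I)] $t_k=0$ and $(\Gamma_0-p_k)/r_k\to Q$;
\item[(II)] $\M^k$ converges to the static flow $Q$ on $\R^3\times(-1,1)$.
\end{itemize}

\begin{lem}\label{lem:persistence}
If $\M^k$ issues from $Q$, then $\M^k$ converges to the static flow $Q$ on $\R^3\times(0,\infty)$.
\end{lem}
\begin{proof}
Let $\NN$ be a subsequential limit. It equals $Q$ at time $0$, and it is empty if $Q$ is. For nonempty $Q$, it suffices to find, for each $s>0$, a point $(y,s)$ at which $\NN$ has density at least $\Theta_Q$. Indeed, we then have
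\[
\Theta_Q\le\Theta(y,s)\le F((y,s),\sqrt s)\le\Theta_Q\,.
\]
By (B2), the slices of $\NN$ on $[0,s)$ are dilates of $Q$ that shrink by mean curvature about $y$. Their mean curvature vanishes, so $Q$ is centered at $y$ and $\NN$ is static on $[0,s)$. We fix $s$ and treat the three types in order.

\emph{Type $\cP$.} Choose $y^+$ and $y^-$ on a line normal to $Q$, on opposite sides of $Q$ and at distance greater than $2\sqrt s$ from it. We claim that, for large $k$ and small $\eps$, these points lie in different chambers of the approximation at time $s$.

In case (I), they correspond to points of different grains, and the claim follows from Theorem \ref{thm:weak} and Lemma \ref{lem:chambers}. In case (II), Lemma \ref{lem:smooth} shows that at time $0$ the segment $[y^-,y^+]$ crosses the approximation exactly once, transversally and at a planar point. The chambers are then different at time $0$, by Lemma \ref{lem:film}(b). By (B2) and (B3), the approximation does not meet $y^\pm$ during $[0,s]$, which proves the claim.

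The segment therefore meets the approximation at time $s$. By (B2), it contains a point at which $\NN$ has density at least $1$.

\emph{Types $\cY$ and $\cT$.} We may assume that $Q$ is centered at the origin. Choose $R_k\to\infty$ so slowly that the following holds: whenever $|q_k|\le R_k$ and $Q-q_k\to Q'$ along a subsequence, the flows $\M^k-q_k$ issue from $Q'$. This is possible by a diagonal argument. Then choose approximations $\widetilde\KK^k$, with $\eps_k$ so small that $\widetilde\KK^k-q_k$ and $(\M^k-q_k)\times\R$ have the same limits for all such $q_k$.

For type $\cY$, let $D_k$ be the closed disk of radius $R_k$ about the origin that is orthogonal to the edge. For type $\cT$, let $D_k:=\overline B_{R_k}$. If $q_k\in D_k$ and $|q_k|\to\infty$, every limit $Q'$ is empty or of a type already treated. Hence $\widetilde\KK^k-q_k$ converges for positive times to the static flow $Q'\times\R$, and it does so smoothly by Lemma \ref{lem:smooth}.

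It follows that, at time $s$ and in the unit neighborhood of $\de D_k$, the film $\widetilde\KK^k$ is a perturbation of $Q\times\R$ that tends to zero in $C^1$. Part (b) or (c) of Lemma \ref{lem:junction} gives a point $y_k\in D_k$ at which $\widetilde\KK^k$ has density at least $\Theta_Q$ at time $s$. If $y_k$ were unbounded, the choice $q_k=y_k$ would give a point of density at least $\Theta_Q$ in a static cone of lower type. So $y_k$ is bounded, and any limit point is the required $y$.
\end{proof}

\subsection{The linearized problem}

On the face of $\cT$ spanned by $a_i$ and $a_j$, we use the unit normal $\nu_{ij}=-\nu_{ji}$ in the direction of $a_i\times a_j$. A normal field $v$ has components $v_{ij}=-v_{ji}$. We call it a \emph{Jacobi field} if it is smooth on each closed face away from the apex and satisfies
\begin{equation}\label{eq:linear}
\left\{\begin{aligned}
&\de_tv_{ij}=\Delta v_{ij}&&\text{on each face}\,,\\
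&\textstyle\sum_{j\ne i}v_{ij}=0&&\text{on the ray through }a_i\,,\\
&\de_\eta v_{ij}\text{ is independent of }j&&\text{on the ray through }a_i\,,
\end{aligned}\right.
\end{equation}
where $\eta$ is the inner conormal of the face.

Near a ray we identify its three faces by rotation. The sum of the three components then satisfies a Dirichlet condition, and their differences satisfy a Neumann condition. By reflection, the interior estimates for the heat equation hold for Jacobi fields away from the apex.

A flow that is smoothly close to $\cT$ near a point of a ray can be described as follows. Let $a$ be the direction of the ray, and let $\eta_l$ and $\nu_l=a\times\eta_l$, $l=1,2,3$, be the conormals and normals of its faces. The edge is $\zeta\mapsto\zeta a+g(\zeta,t)$, with $g\perp a$, and the walls are
\begin{equation}\label{eq:graphs}
\big\{\xi\eta_l+\zeta a+u_l(\xi,\zeta,t)\nu_l:\ \xi\ge g\cdot\eta_l\big\}\,,\qquad\text{with}\qquad u_l(g\cdot\eta_l,\zeta,t)=g\cdot\nu_l\,.
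\end{equation}
Away from the rays, each wall is simply the graph of a function $u$ over a face.

\begin{lem}\label{lem:linearization}
Let $U$ be a bounded open set with $0\notin\overline U$. Suppose that a smooth flow with triple edges in $U\times(-1,0]$ is sufficiently close to the static cone $\cT$ in $C^{20}$, and lies within distance $E\le1$ of it. Then, on compact subsets, $u$, $g$, and their first two spatial derivatives are bounded by $CE$. For a sequence of such flows with $0<E\to0$, a subsequence of $u/E$ converges locally uniformly to a Jacobi field $v$ with $|v|\le1$.
\end{lem}
\begin{proof}
We work near a ray, the other case being simpler. The slopes are small, so at points of the $l$th wall with $\xi\ge10|g|$ the distance from $\cT$ is $|u_l|$. Take $\xi=10|g|$ and $l$ such that $|g\cdot\nu_l|\ge|g|/2$. Then \eqref{eq:graphs} gives $|g|\le CE$, and consequently $|u_l|\le CE$ everywhere and for each $l$. Interpolation with the $C^{20}$ bound shows that all space-time derivatives of $u_l$ and $g$ up to order five are $O(E^{3/4})$.

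Set $\tilde u_l(\xi,\zeta,t):=u_l(\xi+g\cdot\eta_l,\zeta,t)$ for $\xi\ge0$. The equation of motion and the angle condition differ from their linear parts by terms at least quadratic in these derivatives. Therefore
\[
\de_t\tilde u_l-\Delta\tilde u_l=O(E^{3/2})\,,
\]
and, on $\{\xi=0\}$,
\[
\tilde u_1+\tilde u_2+\tilde u_3=0\qquad\text{and}\qquad\de_\xi\tilde u_l-\de_\xi\tilde u_m=O(E^{3/2})\,,
\]
with errors measured in $C^2$.

We apply the boundary Schauder estimates for the heat equation to the sum and to the differences. They bound $\tilde u_l/E$ in the parabolic H\"older space of order $5/2$. Since $g=\frac23\sum_l\tilde u_l\nu_l$ on $\{\xi=0\}$, the stated bounds follow, and any limit solves \eqref{eq:linear}. Finally, $\tilde u_l-u_l=O(E^2)$ where both are defined, so the limits obtained in different charts agree.
\end{proof}

The spectral computation in the next proof is the usual one for equilateral graphs (see von Below \cite{Bel85}). That the static Jacobi fields of degree one on $\cT$ are rotations is known from \cite{CES22}.

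\begin{lem}\label{lem:Jacobi}
Let $1<\gamma<\pi/\omega$, and let $v$ be a Jacobi field with $|v|\le1$ for $0<|y|\le1$ and $-1\le t\le0$. There are $c\in\R^3$ and a skew-symmetric matrix $S$, with $|c|+|S|\le C$, such that
\[
|v_{ij}(y,t)-(c+Sy)\cdot\nu_{ij}|\le C\big(|y|+|t|^{1/2}\big)^\gamma
\]
for $0<|y|\le1/4$ and $-1/4\le t\le0$. The constant $C$ depends only on $\gamma$.
\end{lem}
\begin{proof}
\emph{The angular operator.} Consider $-\de_\theta^2$ on the net $\cT\cap\de B_1$, with the junction conditions in \eqref{eq:linear}. It is self-adjoint and nonnegative, with compact resolvent. Let $\varphi$ be an eigenfunction with eigenvalue $\lambda^2$. On each arc we measure $\theta\in[0,\omega]$ from $a_i$, so that $\varphi_{ji}(\theta)=-\varphi_{ij}(\omega-\theta)$.

If $\lambda=0$, the $\varphi_{ij}$ are antisymmetric constants with $\sum_j\varphi_{ij}=0$. These form a space of dimension three, which consists of the fields $c\cdot\nu_{ij}$.

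If $\lambda>0$, then $\psi_{ij}:=\varphi_{ij}'$ defines a nonzero scalar function on the net. It is continuous at each $a_i$, with value $d_i$, and $\sum_j\psi_{ij}'(0)=-\lambda^2\sum_j\varphi_{ij}(0)=0$. For $\lambda<\pi/\omega$ we have
\[
\psi_{ij}(\theta)=\frac{d_i\sin\lambda(\omega-\theta)+d_j\sin\lambda\theta}{\sin\lambda\omega}\,,\qquad\text{so that}\qquad\sum_{j\ne i}d_j=3\cos(\lambda\omega)\,d_i\,.
\]
The adjacency matrix of the complete graph on four vertices has the eigenvalue $3$ and the triple eigenvalue $-1$. Hence $\cos\lambda\omega=-1/3$, that is, $\lambda=1$. The eigenspace has dimension at most three, and it consists of the fields $Sy\cdot\nu_{ij}$. All other eigenvalues are at least $\Lambda^2$, where $\Lambda:=\pi/\omega<2$.

\emph{The six lowest modes.} Let $r:=|y|$, and let $m(r,t)$ be the coefficient of $v$ along an eigenfunction with $\lambda\in\{0,1\}$. In polar coordinates $(r,\vartheta)$ of $\R^2$, the function $m(r,t)\cos\lambda\vartheta$ is a bounded solution of the heat equation on the punctured disk. Comparison with small multiples of $\log(1/r)$ shows that the puncture is removable. Taylor's formula then gives $m=m_0r^\lambda+O(r^2+|t|)$. These modes add up to $(c+Sy)\cdot\nu_{ij}+O(r^2+|t|)$.

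\emph{The remaining modes.} Their sum $\hat v$ is a Jacobi field. Let $f(r,t)$ be the $L^2$ norm of $\hat v(r,\cdot,t)$ on the net, so that $f\le M$ for an absolute constant $M$. Where $f>0$, the Cauchy--Schwarz inequality gives
\[
Lf:=\de_tf-\de_r^2f-\frac{\de_rf}{r}+\frac{\Lambda^2}{r^2}f\le0\,.
\]
Set $\tau:=t+1$, $\kappa:=\min\{1,2(\Lambda^2-\gamma^2)/\gamma\}$, and $h:=(r^2/\kappa\tau)^{\gamma/2}$. Where $h\le1$,
\[
Lh=h\Big(\frac{\Lambda^2-\gamma^2}{r^2}-\frac\gamma{2\tau}\Big)\ge0\,.
\]
Moreover $L1\ge0$ and $L\log(1/r)\ge0$. For $\delta>0$, consider
\[
f-M\min\{1,h\}-\delta\log(1/r)\,.
\]
This function is nonpositive at $\tau=0$, at $r=1$, and near $r=0$. The differential inequalities exclude a positive maximum elsewhere. Letting $\delta\to0$, we obtain $f\le Cr^\gamma$ for $t\ge-1/2$. The local estimates for Jacobi fields on dyadic annuli turn this into $|\hat v|\le C|y|^\gamma$.
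\end{proof}

\subsection{The motion of the vertices}

\begin{thm}[Regularity near Plateau cones]\label{thm:local}
Suppose that rescalings $\M^k$ of $\M$ converge to a static Plateau cone $Q$ on $\R^3\times J$, with $J$ an open interval. On each compact subset of $\R^3\times J$, the flow $\M^k$ is classical for large $k$, and its slices converge to $Q$ face by face in $C^1$. If $Q$ is of type $\cT$, there is exactly one vertex near its apex at each time.
\end{thm}
\begin{proof}
By Lemma \ref{lem:smooth}, only the apex of $Q=\cT$ needs attention. After a translation and a dilation we may assume that $J\supset[-10,10]$, and it suffices to treat $|t|\le1$. We call a point \emph{heavy} if its density is at least $\Theta_\cT$.

For large $k$, the flow $\M^k$ has a heavy point in $B_1$ at each time $|t|\le6$. These points tend uniformly to the origin. Moreover, by (B2) and the convergence at a fixed scale,
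\begin{equation}\label{eq:entropy}
F(X,r)\le\Theta_\cT+o(1)\qquad\text{uniformly for }X\in B_2\times[-6,6]\text{ and }r\le1\,.
\end{equation}
Here and below, $o(1)$ refers to $k\to\infty$.

\medskip
\emph{Step 1: the flow is close to a tetrahedral cone at all scales.} Fix a metric for the convergence of flows on $\R^3\times(-1,1)$. For a heavy point $X\in B_1\times[-5,5]$ and $r\le1$, consider the rescaling of $\M^k$ about $X$ at scale $r$. Let $\delta_k(X,r)$ be its distance from the set of static rotated copies of $\cT$. This quantity is continuous in $r$, and it tends to zero uniformly for $r$ bounded below. We claim that it tends to zero uniformly for all $r\le1$.

By Lemma \ref{lem:smooth}, there is $\delta_1>0$ with the following property. Any rescaling of $\M$ within distance $\delta_1$ of a static rotated copy of $\cT$ is, at all times $|s|\le1/2$, close to it in $C^2$ on $B_2\setminus B_{1/2}$ and has a heavy point in $B_1$.

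Suppose that the claim fails. Decreasing $\delta_1$ and passing to a subsequence, we find $X_k$ and $r_k\to0$ such that
\[
\delta_k(X_k,r_k)=\delta_1\qquad\text{and}\qquad\delta_k(X_k,r)\le\delta_1\quad\text{for }r_k\le r\le1\,.
\]
Let $\NN$ be a limit of the rescalings about $X_k$ at scale $r_k$. It is defined for all times, and its Gaussian ratios are at most $\Theta_\cT$ by \eqref{eq:entropy}. The origin of space-time is heavy. Applying the choice of $\delta_1$ at the scales $Rr_k$, for arbitrary fixed $R\ge1$, shows that $\NN$ has a heavy point at every time.

By (B2) and (B4), $\NN$ is a static stationary cone centered at the origin. Its link is a tetrahedral net of multiplicity one, made of geodesic arcs that meet at $120^\circ$. A spherical triangle is determined by its angles, so this net is the regular one. Thus $\NN$ is a rotated copy of $\cT$, which contradicts $\delta_k(X_k,r_k)=\delta_1$. The claim is proved.

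By Lemma \ref{lem:smooth}, all these rescalings are therefore smoothly close to rotated copies of $\cT$, on any fixed annulus and for $|s|\le1/2$. The closeness is uniform as $k\to\infty$. Such annuli contain no heavy points. Hence, for $|t|\le5$, the heavy point $x(t)\in B_1$ is unique and satisfies
\begin{equation}\label{eq:half}
|x(t)-x(s)|\le o(1)\,|t-s|^{1/2}\,.
\end{equation}
Off this trajectory, $\M^k$ is a smooth flow with triple edges.

\medskip
\emph{Step 2: comparison of approximating cones.} We omit the index $k$ and write $\Gamma_t$ for the slices of $\M^k$. Define
\[
\beta(t,r):=\frac1r\min_{Q'}\,\sup\big\{\dist(y,Q'):\ y\in\Gamma_s\cap B_r(x(t)),\ t-r^2\le s\le t\big\}\,,
\]
where $Q'$ ranges over the copies of $\cT$ with apex $x(t)$. Let $Q(t,r)$ attain the minimum, and set
\[
E(t,r):=\sup\big\{\beta(s,\rho):\ t-r^2\le s\le t,\ 0<\rho\le r\big\}\,.
\]
By Step 1, $E(t,r)=o(1)$ uniformly for $|t|\le3$ and $r\le1$.

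Suppose that $\Gamma_s\cap B_\rho(x(s))$ lies within distance $\eta\rho$ of each of two copies of $\cT$, with $\eta$ small. Both copies are then near the cone of Step 1, so their faces correspond to each other and to the six walls. Each wall contains a graph over a disk of radius comparable to $\rho$, away from the edges. The planes of corresponding faces thus differ by at most $C\eta\rho$ in the ball. These planes determine the apex and the rays. Consequently, the two apexes differ by at most $C\eta\rho$, and the directions of corresponding rays by at most $C\eta$.

Now rescale so that $t=0$, $r=1$, $x(0)=0$, and $Q(0,1)=\cT$, and put $E:=E(0,1)$. For $-1/4\le s<s'\le0$, we compare $Q(s',\rho)$ with $Q(s,\rho/2)$, where $\rho=2(s'-s)^{1/2}$. This is allowed by \eqref{eq:half}, and it gives
\begin{equation}\label{eq:holder}
|x(s)-x(s')|\le CE\,|s-s'|^{1/2}\,.
\end{equation}
Next we compare $Q(0,1)$ with $Q(s,1/2)$, and each $Q(s,2^{-j})$ with $Q(s,2^{-j-1})$. Summing the errors gives
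\begin{equation}\label{eq:log}
\dist(y-x(s),\cT)\le CE\rho\log(2/\rho)\qquad\text{for }y\in\Gamma_s\cap B_\rho(x(s)),\quad\rho\le1/2\,,
\end{equation}
whenever $-1/4\le s\le0$.

\medskip
\emph{Step 3: decay.} Fix $\gamma$ with $1+\alpha<\gamma<\pi/\omega$. We show that there is $\theta\in(0,1/8)$ such that, for large $k$,
\begin{equation}\label{eq:decay}
\beta(t,\theta r)\le(\theta/2)^\alpha E(t,r)\qquad\text{whenever }|t|\le3\text{ and }r\le1\,.
\end{equation}
Suppose that this fails for a given $\theta$ along a sequence, and normalize as in Step 2. Then $E>0$ and $E\to0$. By Lemma \ref{lem:linearization}, a subsequence of $u/E$ converges away from the apex to a Jacobi field $v$ with $|v|\le1$. By \eqref{eq:holder}, we may assume that $x(s)/E$ converges uniformly on $[-1/4,0]$ to a function $b(s)$ with $b(0)=0$. Passing to the limit in \eqref{eq:log}, we find
\[
|v_{ij}(y,s)-b(s)\cdot\nu_{ij}|\le C|y|\log(2/|y|)\qquad\text{for }|y|\le1/4\,.
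\]
We apply Lemma \ref{lem:Jacobi} at scale $1/2$ and let $y\to0$. Since the normals $\nu_{ij}$ span $\R^3$, we obtain $|b(s)-c|\le C|s|^{\gamma/2}$. Therefore $c=0$ and $|b(s)|\le C|s|^{\gamma/2}$.

We test $\beta(0,\theta)$ with the cone $Q':=\exp(ES)\cT$. Let $0<\sigma<\theta$, $-\theta^2\le s\le0$, and $y\in\Gamma_s$. If $\sigma\le|y|\le\theta$, the convergence of $u/E$ gives
\[
\dist(y,Q')\le\big(C\theta^\gamma+o(1)\big)E\,.
\]
This also holds near the edges, because by \eqref{eq:graphs} their displacement is determined by the three graph functions. If $|y|<\sigma$, then \eqref{eq:log} and the bound on $b$ give
\[
\dist(y,Q')\le\big(C\theta^\gamma+C\sigma\log(2/\sigma)+o(1)\big)E\,.
\]
Letting $k\to\infty$ and then $\sigma\to0$, we get $\limsup\beta(0,\theta)/E\le C\theta^{\gamma-1}$, with $C$ depending only on $\gamma$. This is a contradiction as soon as $C\theta^{\gamma-1}<(\theta/2)^\alpha$, and \eqref{eq:decay} follows.

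Now let $|t|\le2$, $t-(\theta r/2)^2\le s\le t$, and $\rho\le\theta r/2$. Then
\[
\beta(s,\rho)\le(\theta/2)^\alpha E(s,\rho/\theta)\le(\theta/2)^\alpha E(t,r)\,.
\]
Hence $E(t,\theta r/2)\le(\theta/2)^\alpha E(t,r)$. Iterating, we arrive at
\begin{equation}\label{eq:power}
E(t,r)\le o(1)\,r^\alpha\qquad\text{for }|t|\le2\text{ and }r\le1\,.
\end{equation}

\medskip
\emph{Step 4: conclusion.} Together with \eqref{eq:holder}, estimate \eqref{eq:power} gives $|x(t)-x(s)|\le o(1)|t-s|^{(1+\alpha)/2}$. By Step 2, the cones $Q(t,r)$ converge as $r\to0$ to a cone $Q_t$, with rotation error $o(1)r^\alpha$. The flow in $B_r(x(t))\times[t-r^2,t]$ thus lies within distance $o(1)r^{1+\alpha}$ of $Q_t$.

Fix $t$ and choose coordinates in which $Q_t=\cT$. We apply Lemma \ref{lem:linearization} on each dyadic annulus. At distance $r$ from the apex, the graph functions of the six walls and of the four edges satisfy
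\begin{equation}\label{eq:weighted}
|D^ju|+|D^jg|\le o(1)\,r^{1+\alpha-j}\,,\qquad j=0,1,2\,.
\end{equation}
This is the required curvature bound.

It remains to exhibit a chart. Let $g_i$ describe the edge near the ray through $a_i$. Choose smooth functions $\chi_i$ on the unit sphere, equal to $1$ near $a_i$ and with small disjoint supports, and put
\[
G(y):=\sum_i\chi_i(y/|y|)\,g_i(y\cdot a_i)\,.
\]
On a face with normal $\nu$, let $G^\top$ be the tangential part of $G$ and set
\[
\phi(y):=y+G^\top(y)+u\big(y+G^\top(y)\big)\nu\,.
\]
The map $y+G^\top(y)$ has gradient close to the identity and sends the two rays onto the boundary of the domain of $u$. So $\phi$ parametrizes the wall near the vertex. By \eqref{eq:graphs}, $\phi=y+g_i$ on the $i$th ray, so the six parametrizations fit together.

The map $\phi-\mathrm{id}$ satisfies the bounds \eqref{eq:weighted} on each convex sector. It is therefore of class $C^{1,\alpha}$ with norm $o(1)$, and its differential vanishes at the origin. Finally, the area bounds show that the vertex carries no mass.
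\end{proof}

\begin{thm}[Main existence result]\label{thm:main}
Let $\Gamma_0\subset\R^3$ be a foam of class $C^1$, and let $0<\alpha<\pi/\omega-1$. There is $t_*>0$ such that the flow $\M$ of Theorem \ref{thm:weak} is classical in $\R^3\times(0,t_*)$. The initial datum is attained in the following sense.
\begin{itemize}
\item[(a)] As $t\to0$, $\ha^2\res\Gamma_t\to\ha^2\res\Gamma_0$, and the Hausdorff distance between $\Gamma_t$ and $\Gamma_0$ is $o(\sqrt t)$.
\item[(b)] If $p_k\in\Gamma_0$ and $t_k\to0$, then along a subsequence $(\Gamma_{t_k}-p_k)/\sqrt{t_k}$ and $(\Gamma_0-p_k)/\sqrt{t_k}$ converge locally, face by face in $C^1$, to the same Plateau cone.
\item[(c)] Exactly one vertex trajectory starts from each vertex of $\Gamma_0$, and there are no other vertices.
\end{itemize}
\end{thm}
\begin{proof}
Let $t_k\to0$, and let $p_k$ be any points with $\dist(p_k,\Gamma_0)\le2\sqrt{t_k}$. By (B3), this covers all points of $\Gamma_{t_k}$. Rescale $\M$ about $(p_k,0)$ at scale $\sqrt{t_k}$. By Lemma \ref{lem:initial}, a subsequence issues from a Plateau cone $Q$. By Lemma \ref{lem:persistence}, it converges to the static cone $Q$ for all positive times. By Theorem \ref{thm:local}, the rescaled flows are eventually classical near $\overline B_1\times\{1\}$, and their slices at time $1$ converge to $Q$ face by face in $C^1$.

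In particular, points at which $\M$ is not classical cannot accumulate at time zero, which gives $t_*$. The same convergence proves (b) and the distance estimate in (a). The convergence of the measures is part of Theorem \ref{thm:weak}.

If $p_k$ is a vertex of $\Gamma_{t_k}$, then $Q$ is of type $\cT$ with apex at the origin. By Lemma \ref{lem:initial}, $p_k$ lies within distance $o(\sqrt{t_k})$ of a vertex of $\Gamma_0$. Conversely, taking $p_k$ equal to a vertex of $\Gamma_0$ shows that $\Gamma_{t_k}$ has exactly one vertex within distance $\sqrt{t_k}$ of it. This proves (c), after decreasing $t_*$ if necessary.
\end{proof}

\begin{thm}[The motion at later times]\label{thm:later}
Let $X=(x,t)$ with $t>0$. If one tangent flow of $\M$ at $X$ coincides for negative times with a static Plateau cone, then $\M$ is classical in a full space-time neighborhood of $X$. The set of points with $\Theta<2$ near which $\M$ is not classical has parabolic Hausdorff dimension at most $1$. The times at which such points occur form a set of dimension at most $1/2$.
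\end{thm}
\begin{proof}
Let the tangent flow be obtained along the scales $r_k$. The rescalings about $(x,t-r_k^2)$ at scale $r_k$ issue from the cone, as in case (II). Lemma \ref{lem:persistence} and Theorem \ref{thm:local} show that they are eventually classical near $(0,1)$, which corresponds to $X$.

Now consider a nonempty stationary integral two-dimensional cone in $\R^3$ of density less than $2$. By Allard \& Almgren \cite{AllAlm76}, its link is a finite geodesic net. This net has multiplicity one, only triple junctions, and length less than $4\pi$. Of the ten such nets without the length restriction, listed by Taylor \cite{Tay76}, only the links of $\cP$, $\cY$, and $\cT$ are that short.

Hence, at a nonclassical point with $\Theta<2$, no tangent flow is static for negative times. Each tangent flow then has at most one direction of translation invariance. The stratification theorem of White \cite{Whi97} bounds the parabolic dimension of the set of such points by $1$. Projection onto the time axis gives the last assertion.
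\end{proof}

\section{Concluding remarks}

We have shown that every compact foam obeying Plateau's laws moves classically by mean curvature for a positive time. This removes, for foams in three dimensions, the exclusion of vertices from the existence theorems of Depner, Garcke \& Kohsaka \cite{DGK14} and Schulze \& White \cite{SchWhi20}. The initial walls need only be of class $C^1$, and no compatibility condition is imposed on their curvatures.

The argument divides the work between a variational problem and a linear one. Treating the film as a set that meets all noncontractible loops, as Giusteri, Lussardi \& Fried \cite{GLF17} do for an elastic frame, spares us any parametrization of the moving junctions. It also keeps the four chambers around a vertex apart, so that the vertex survives at every scale. Once that is known, its regularity is governed by the spectrum of the tetrahedral net.

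Several questions are left open. We have not proved uniqueness of the classical motion, nor differentiability of the vertex trajectories. A natural aim would be to extend to foams with vertices the weak--strong uniqueness theorem that Hensel \& Laux \cite{HenLau23} proved for double bubbles. Theorem \ref{thm:later} says nothing about points of density two or more, which include those where two edges collide during coarsening. Finally, we have considered only closed foams. Films attached to a fixed frame would require a theory at the boundary, for which the classification of boundary cones by De Lellis \& Glaudo \cite{DeLGla26} is a natural starting point.

\begin{thebibliography}{99}\small

\bibitem{All72} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95 (1972).

\bibitem{AllAlm76} W.~K. Allard and F.~J. Almgren. The structure of stationary one dimensional varifolds with positive density. \emph{Invent. Math.} 34 (1976).

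\bibitem{Bel85} J. von Below. A characteristic equation associated to an eigenvalue problem on $c^2$-networks. \emph{Linear Algebra Appl.} 71 (1985).

\bibitem{Bra78} K.~A. Brakke. \emph{The Motion of a Surface by Its Mean Curvature}. Princeton University Press, 1978.

\bibitem{BroRei93} L. Bronsard and F. Reitich. On three-phase boundary motion and the singular limit of a vector-valued Ginzburg--Landau equation. \emph{Arch. Ration. Mech. Anal.} 124 (1993).

\bibitem{CasLih26} M. Caselli and Z. Lihn. Tetrahedral points and classification of Almgren-minimizing sets in $\R^3$. arXiv:2610.24362 (2026).

\bibitem{CES22} M. Colombo, N. Edelen, and L. Spolaor. The singular set of minimal surfaces near polyhedral cones. \emph{J. Differential Geom.} 120 (2022).

\bibitem{Dav09} G. David. H\"older regularity of two-dimensional almost-minimal sets in $\R^n$. \emph{Ann. Fac. Sci. Toulouse Math.} 18 (2009).

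\bibitem{DDG19} C. De Lellis, A. De Rosa, and F. Ghiraldin. A direct approach to the anisotropic Plateau problem. \emph{Adv. Calc. Var.} 12 (2019).

\bibitem{DGM17} C. De Lellis, F. Ghiraldin, and F. Maggi. A direct approach to Plateau's problem. \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{DeLGla26} C. De Lellis and F. Glaudo. Boundary Plateau laws I. arXiv:2610.37559 (2026).

\bibitem{DGK14} D. Depner, H. Garcke, and Y. Kohsaka. Mean curvature flow with triple junctions in higher space dimensions. \emph{Arch. Ration. Mech. Anal.} 211 (2014).

\bibitem{Fre10} A. Freire. Mean curvature motion of triple junctions of graphs in two dimensions. \emph{Comm. Partial Differential Equations} 35 (2010).

\bibitem{GLF17} G.~G. Giusteri, L. Lussardi, and E. Fried. Solution of the Kirchhoff--Plateau problem. \emph{J. Nonlinear Sci.} 27 (2017).

\bibitem{HarPug16} J. Harrison and H. Pugh. Existence and soap film regularity of solutions to Plateau's problem. \emph{Adv. Calc. Var.} 9 (2016).

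\bibitem{HenLau23} S. Hensel and T. Laux. Weak-strong uniqueness for the mean curvature flow of double bubbles. \emph{Interfaces Free Bound.} 25 (2023).

\bibitem{Hui90} G. Huisken. Asymptotic behavior for singularities of the mean curvature flow. \emph{J. Differential Geom.} 31 (1990).

\bibitem{Ilm94} T. Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.} 108 (1994).

\bibitem{INS19} T. Ilmanen, A. Neves, and F. Schulze. On short time existence for the planar network flow. \emph{J. Differential Geom.} 111 (2019).

\bibitem{KimTon17} L. Kim and Y. Tonegawa. On the mean curvature flow of grain boundaries. \emph{Ann. Inst. Fourier} 67 (2017).

\bibitem{KNS78} D. Kinderlehrer, L. Nirenberg, and J. Spruck. Regularity in elliptic free boundary problems I. \emph{J. Analyse Math.} 34 (1978).

\bibitem{LawMor94} G. Lawlor and F. Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.} 166 (1994).

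\bibitem{Mul56} W.~W. Mullins. Two-dimensional motion of idealized grain boundaries. \emph{J. Appl. Phys.} 27 (1956).

\bibitem{SchWhi20} F. Schulze and B. White. A local regularity theorem for mean curvature flow with triple edges. \emph{J. Reine Angew. Math.} 758 (2020).

\bibitem{Sim93} L. Simon. Cylindrical tangent cones and the singular set of minimal submanifolds. \emph{J. Differential Geom.} 38 (1993).

\bibitem{Sim68} J. Simons. Minimal varieties in Riemannian manifolds. \emph{Ann. of Math.} 88 (1968).

\bibitem{StuTon25} S. Stuvard and Y. Tonegawa. The epsilon-regularity theorem for Brakke flows near triple junctions. Preprint (2025).

\bibitem{Tay76} J.~E. Taylor. The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces. \emph{Ann. of Math.} 103 (1976).

\bibitem{TonWic16} Y. Tonegawa and N. Wickramasekera. The blow up method for Brakke flows: networks near triple junctions. \emph{Arch. Ration. Mech. Anal.} 221 (2016).

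\bibitem{Whi97} B. White. Stratification of minimal surfaces, mean curvature flows, and harmonic maps. \emph{J. Reine Angew. Math.} 488 (1997).

\bibitem{Whi05} B. White. A local regularity theorem for mean curvature flow. \emph{Ann. of Math.} 161 (2005).

\end{thebibliography}

\end{document}
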